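\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{Uniform bounds for the greatest prime factor of an arithmetic progression}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 11N25, 11B25, 11L07.}
\keywords{Sylvester's theorem, greatest prime factor, arithmetic progression, bilinear Kloosterman sums.}

\begin{abstract}
For coprime $n$ and $d$, the product $n(n+d)\cdots(n+(k-1)d)$ is shown to have a prime factor of order at least the smaller of its last term and $k(\log k)^{4/3}(\log\log k)^{-1/3}$. If the last term lies between $k^2$ and a fixed power of $k$, the gain over Sylvester's theorem is a power of $k$.
\end{abstract}

\maketitle

\section{Introduction}

Let $n$, $d$ and $k\ge 3$ be positive integers with $\gcd(n,d)=1$. Write $N=n+(k-1)d$, and let $P(n,d,k)$ be the greatest prime factor of
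\[
n(n+d)\cdots(n+(k-1)d).
\]
A long-standing problem is to decide how large $P(n,d,k)$ must be in terms of $k$. Sylvester \cite{Syl} proved in 1892 that $P(n,d,k)>k$ whenever $n\ge d+k$. For consecutive integers with $n\ge k^{3/2}$, Erd\H{o}s \cite{Er55} reached the order $k\log k$, and the work of Ramachandra, Jutila and Shorey \cite{RS,Ju,Sh} led in 1974 to
\begin{equation}\label{shorey}
P(n,1,k)\gg k\log k\,\frac{\log\log k}{\log\log\log k}.
\end{equation}

Less is known for a general difference; see the survey \cite{ST07}. If $N\ge k^{1+\varepsilon}$, the argument of Erd\H{o}s still gives $P(n,d,k)\gg_\varepsilon k\log k$, and Shorey and Tijdeman \cite{ST90} proved that $P(n,d,k)\gg_\varepsilon k\log\log N$. The proof of \eqref{shorey} does not carry over. It needs exponential sums with the smooth phase $m\mapsto n/m$, and for large $d$ these become very short Kloosterman sums.

Our main result goes beyond $k\log k$ by a power of $\log k$, uniformly in $n$ and $d$.

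\begin{theorem}\label{main}
We have
\[
P(n,d,k)\gg \min\left\{N,\ k\,\frac{(\log k)^{4/3}}{(\log\log k)^{1/3}}\right\}.
\]
\end{theorem}

The first entry of the minimum is needed, because $P(n,d,k)\le N$. Theorem~\ref{main} comes from two estimates with unrelated proofs. The first is strong when $\log N/\log k$ is small, and the second when it is large.

\begin{theorem}\label{small}
There is an absolute constant $c>0$ such that
\[
P(n,d,k)\gg k\min\left\{(N/k)^c,\ k^{c(\log k/\log N)^3}\right\}.
\]
In particular, $P(n,d,k)\gg k^{1+c/A^3}$ if $k^2\le N\le k^A$.
\end{theorem}

\begin{theorem}\label{large}
For $N\ge k^2$, we have
\[
P(n,d,k)\gg k\min\left\{\log N,\ \frac{(\log k)^2}{\log\log k}\right\}.
\]
\end{theorem}

We know of no earlier bound of larger order than $k\log k$ that holds for every $d$ and every $N\ge k^2$. For $d=1$, Theorem~\ref{main} is also stronger than \eqref{shorey}. In that special case Theorem~\ref{small} is not the best available tool: Jutila \cite{Ju} and Sander obtained a square in place of the cube, in a range reaching $\log n\asymp(\log k)^{3/2}(\log\log k)^{-1/2}$ (see \cite[Section 3.2]{ST16}).

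Under the $abc$-conjecture, Shorey and Tijdeman \cite[Theorem 8.2]{ST16} showed that $P(n,1,k)\gg k\log n$ for large $k$ and $n>k^{3/2}$. Theorem~\ref{large} attains this order unconditionally, and for every $d$, as long as $\log N\le(\log k)^2/\log\log k$. For enormous $N$, linear forms in logarithms give more than Theorem~\ref{large}.

These results do not determine the true order of $P(n,d,k)$. In particular, we do not answer Erd\H{o}s's question whether $P(n,1,k)\ge\min\{n,k^{1+c}\}$ for $n>k$, with an absolute $c>0$ \cite[Problems 683 and 961]{Bl}.

\section{Discussion}\label{discussion}

We use only the upper half of the progression. Put $k'=\lfloor (k-1)/2\rfloor$ and $n'=N-k'd$. The last $k'$ terms are $n'+id$ with $1\le i\le k'$, and we have $n'\ge k'd$ and $N/2\le n'\le N$. Moreover, $N\ge k^2$ implies $n'\ge k'^2$. After renaming $n'$ and $k'$, and adjusting $c$, it is therefore enough to prove the three theorems for the numbers
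\begin{equation}\label{block}
n+id\quad(1\le i\le k),\qquad\text{where }\gcd(n,d)=1\text{ and }n\ge kd,
\end{equation}
with $n$ in place of $N$. We work with \eqref{block} from now on. These numbers lie in $(n,2n]$, and $P$ denotes the greatest prime factor of their product. Sylvester's theorem gives $P>k$. The theorems are trivial for bounded $k$, so we take $k$ to be large. We set
\[
\lambda=\log k,\qquad r=\frac{\log n}{\log k},\qquad n+id=a_ib_i,
\]
where $a_i$ is composed of primes $\le k$ and $b_i$ of primes $>k$. We write $e(x)=e^{2\pi\sqrt{-1}\,x}$ and $x_+=\max(x,0)$. Implied constants are absolute unless a subscript says otherwise.

Suppose that $P\le kL$ with $L$ small. Every prime factor of $b_i$ is then close to $k$ on the logarithmic scale, so $\log a_i/\lambda$ is almost constant modulo $1$. Its average is at most about $1$, and an upper bound sieve prevents it from concentrating at any point below $1$. Hence $a_i$ is close to $k$ for nearly all $i$, and $r$ is close to an integer. The idea of controlling the small prime factors by counting the large ones goes back to Erd\H{o}s's work on polynomial values \cite{Er52}.

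To exclude this situation, we find many terms divisible by a product of two primes below $k$, the product being slightly larger than $k$.

\begin{proposition}\label{pairs}
Fix $0<c_1\le 10^{-9}$, and let $k$ be large in terms of $c_1$. Let $\rho$ be an integer with $1\le\rho\le\lambda^{1/3}$, put $\beta=c_1\rho^{-2}$, and suppose that $|r-\rho-1|\le\beta$. Let $u_i(t)$ and $v_i(t)$ be the numbers of primes dividing $n+id$ in the intervals
\[
(k^{1-t},k^{1-t+\beta}]\qquad\text{and}\qquad(k^{t+\beta},k^{t+2\beta}],
\]
respectively. Then
\[
\sum_{i\le k}u_i(t)v_i(t)\ge\frac{\beta^2k}{32},\qquad(t\in\mathcal T),
\]
where $\mathcal T$ is a finite union of intervals of total length at least $1/5000$. We have $\mathcal T=[0.34,0.35]$ if $\rho=2$, and $\mathcal T\subset[1/5000,1/4]$ otherwise.
\end{proposition}

The proof uses Karatsuba's method for bilinear Kloosterman sums \cite{Ka}, with moments whose order grows with $r$. Friedlander and Iwaniec \cite{FI}, and later Bourgain and Garaev \cite{BG}, used that method to pass the trivial level of distribution in the Brun--Titchmarsh problem.

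When $r$ is large the difficulty is different. There are too few primes below $kL$ for the $b_i$ to have many distinct prime factors, so most $b_i$ must contain a high power of a prime. The proof of \eqref{shorey} treats this case with linear forms in logarithms. We show instead that the bases of such powers cannot cluster.

\begin{proposition}\label{powers}
Let $0<\delta\le1$, and let $n,d,l,X,H$ be positive integers with
\[
l\ge100,\qquad d\le n\le X^{l/\delta},\qquad 8H\le X^{\delta/320}.
\]
Then there are at most $600/\delta$ integers $m\in[X,X+H]$ such that $m^l$ divides $n+id$ for some integer $i\in[0,X]$.
\end{proposition}

The bound does not depend on $l$. Its proof follows the pattern of Thue's method, with an auxiliary function from the box principle and a Wronskian to limit its zeros. Related spacing results appear in the work of Filaseta and Trifonov \cite{FT} for a fixed exponent, and of Konyagin \cite{Ko} for derivatives of growing order.

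Theorem~\ref{small} gains a factor $\exp(c\lambda/r^3)$ over $k$, and Theorem~\ref{large} gains a factor $r\lambda$. They balance at $r\asymp(\lambda/\log\lambda)^{1/3}$, which accounts for the exponent $4/3$.

\section{Proof of Theorem~\ref{main}}

We assume Theorems~\ref{small} and~\ref{large} for the numbers \eqref{block}, and let $c$ be the constant in the former.

Suppose first that $n\le k\lambda^{2/c}$. Then $d\le(\log n)^{2/c}$ and $k\ge n(\log n)^{-2/c}$. The numbers \eqref{block} are all the integers in $(n,n+kd]$ congruent to $n$ modulo $d$. By Lemma~\ref{SW} with $A=2/c+1$, the sum of $\log p$ over the primes among them is
\[
\frac{kd}{\varphi(d)}+O\left(\frac{k}{\log n}\right)>0.
\]
Hence $P>n$. This is the only ineffective step in the paper.

Suppose next that $n>k\lambda^{2/c}$ and $r^3\le c\lambda/(2\log\lambda)$. Both entries of the minimum in Theorem~\ref{small} are at least $\lambda^2$, so $P\gg k\lambda^2$.

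In the remaining case, $n\ge k^2$ and $\log n=r\lambda\gg\lambda^{4/3}(\log\lambda)^{-1/3}$. Theorem~\ref{large} then gives the required bound. \qed

\section{Proof of Theorem~\ref{small}}

If $r^3>\lambda$, the claim follows from $P>k$. So assume that $r^3\le\lambda$, and put
\[
L=\max\{3,P/k\},\qquad \kappa=\sum_{p\mid d}\frac{\log p}{p-1},\qquad \eta=\frac{3r\log L+2\kappa}{\lambda}.
\]
Note that $P\ge kL/3$, that $\eta\ge 3r/\lambda$, and that $\kappa\ll\log\log 3d\ll\log\lambda$.

Let $c_0>0$ be a small absolute constant, to be chosen at the end. If $\eta>c_0r^{-2}$, then
\[
3r\log L+2\kappa>c_0\lambda r^{-2}\ge c_0\lambda^{1/3}.
\]
Here $\kappa$ is negligible, so $\log L\gg\lambda/r^3$, as required. We may thus suppose that
\begin{equation}\label{eta small}
\eta\le c_0r^{-2}.
\end{equation}

\subsection{The size of $a_i$}

Put $X_i=\log a_i/\lambda$. The number $b_i$ is a product of $\Omega_i\le2r$ primes in $(k,kL]$, counted with multiplicity. Since $n<a_ib_i\le2n$, we have
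\begin{equation}\label{lattice}
|X_i-(r-\Omega_i)|\le\eta,\qquad(1\le i\le k).
\end{equation}

We claim that
\begin{equation}\label{deficit}
\sum_{i\le k}(1-X_i)_+\ll\eta k.
\end{equation}
The indices with $X_i>1-3\eta$ contribute at most $3\eta k$. For every other index, $r-\Omega_i$ lies in $[-\eta,1-2\eta]$, which contains at most one element of $r+\mathbb Z$. By \eqref{lattice}, the corresponding $a_i$ all lie in one interval $[Y,YZ^2]$, where $Z=k^\eta$. They are coprime to $d$, and they are at most $k^{1-3\eta}\le k/2$.

Fix such a value $a$. The indices with $a\mid n+id$ form one residue class modulo $a$, and the quotients $(n+id)/a$ form a progression with difference $d$ and at most $k/a+1$ terms. If $a_i=a$, the quotient has no prime factor $\le k$. Lemma~\ref{sieve} therefore gives
\[
\sum_{i:\,a_i=a}(1-X_i)\ll\frac{\log(k/a)}{\lambda}\cdot\frac{d}{\varphi(d)}\cdot\frac{k/a}{\log(k/a)}=\frac{d}{\varphi(d)}\cdot\frac{k}{a\lambda}.
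\]
Since $\log Z\ge\max\{2\kappa,1\}$, we may sum over $a$ by Lemma~\ref{harmonic}. The result is $O(k\log Z/\lambda)=O(\eta k)$, which proves \eqref{deficit}.

By Lemma~\ref{erdos},
\[
\sum_{i\le k}(X_i-1)\le2r\pi(k)\ll\eta k.
\]
Adding twice \eqref{deficit}, we obtain
\begin{equation}\label{concentration}
\sum_{i\le k}|X_i-1|\ll\eta k.
\end{equation}
In particular, $X_i=1+O(\eta)$ for some $i$. By \eqref{lattice}, there is an integer $\rho\ge0$ such that
\begin{equation}\label{near integer}
r=\rho+1+O(\eta).
\end{equation}

If $\rho=0$, then $r\le2$ and \eqref{near integer} gives
\[
\log(n/k)\ll\log L+\log\log 3d.
\]
As $d\le n/k$, it follows that $L\gg(n/k)^c$ for some absolute $c>0$, and the theorem holds. It remains to show that $\rho\ge1$ is impossible.

\subsection{The case $\rho\ge1$}

We have $1\le\rho\le r\le\lambda^{1/3}$ and $r\le3\rho$. Let $c_1\le10^{-9}$ be another small positive constant, and put $\beta=c_1\rho^{-2}$. By \eqref{eta small},
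\begin{equation}\label{eta beta}
\eta\le(c_0/c_1)\beta.
\end{equation}
If $c_0/c_1$ is small enough, then \eqref{near integer} shows that Proposition~\ref{pairs} applies, and \eqref{lattice} shows that every $X_i$ is within $\beta$ of an integer. So every index with $X_i>1+\beta$ belongs to
\[
\mathcal E=\{i\le k: X_i\ge3/2\}.
\]
By \eqref{concentration}, we have $\sum_{i\in\mathcal E}X_i\ll\eta k$.

Let $t\in\mathcal T$. The two intervals in Proposition~\ref{pairs} are disjoint and lie below $k$. If $u_i(t)v_i(t)>0$, then $a_i>k^{1+\beta}$, and so $i\in\mathcal E$. Consequently,
\begin{equation}\label{lower}
\sum_{i\in\mathcal E}u_i(t)v_i(t)\ge\frac{\beta^2k}{32},\qquad(t\in\mathcal T).
\end{equation}

A prime counted by $u_i(t)$ divides $a_i$ and exceeds $k^{1/2}$. There are at most $2X_i$ such primes, and each is counted for a set of $t$ of measure at most $\beta$. Hence
\[
\int_{\mathcal T}\sum_{i\in\mathcal E}u_i(t)\,dt\le2\beta\sum_{i\in\mathcal E}X_i\ll\beta\eta k.
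\]
We can therefore fix $t\in\mathcal T$ with $\sum_{i\in\mathcal E}u_i(t)\ll\beta\eta k$. For this $t$, the indices with $v_i(t)\le9$ contribute $O(\beta\eta k)$ to \eqref{lower}.

If $\rho=2$ there are no other indices, because $t\ge0.34$ and $2n<k^{3.4}$. If $\rho\ne2$, the primes $q$ in $(k^{t+\beta},k^{t+2\beta}]$ are at most $k^{1/3}$. By Mertens' theorem their reciprocals sum to $O(\beta+1/\lambda)=O(\beta)$. A product $w\le k$ of three such primes divides at most $2k/w$ of the numbers \eqref{block}, so
\[
\sum_{i:\,v_i(t)\ge10}v_i(t)\le\sum_{i\le k}\binom{v_i(t)}{3}\le2k\Big(\sum_q\frac1q\Big)^3\ll\beta^3k.
\]
Since $u_i(t)\ll\rho$ and $\rho\beta\le c_1$, these indices contribute $O(c_1\beta^2k)$ to \eqref{lower}.

Using \eqref{eta beta}, we conclude that
\[
\beta^2k\ll\beta\eta k+c_1\beta^2k\le\left(\frac{c_0}{c_1}+c_1\right)\beta^2k,
\]
with an implied constant independent of $c_0$ and $c_1$. Choosing first $c_1$ and then $c_0$ small enough gives a contradiction. \qed

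\section{Proof of Proposition~\ref{pairs}}

\subsection{Choice of parameters}

We construct $\mathcal T$ so that each $t\in\mathcal T$ admits a positive integer $s$ with
\begin{equation}\label{D1}
D_1:=\rho-(2s-1)(1-t)\in[0.02,0.05].
\end{equation}
For given $s$, this condition defines an interval of $t$ of length $0.03/(2s-1)$.

If $\rho\le100$ is odd, take $2s-1=\rho$ and $\mathcal T=[0.02/\rho,0.05/\rho]$. If $\rho\le100$ is even, take $2s-1=\rho+1$ and $\mathcal T=[1.02/(\rho+1),1.05/(\rho+1)]$. If $\rho>100$, take the union of the intervals with $1.1\rho\le2s-1\le1.3\rho$. There are at least $0.09\rho$ of these. They are disjoint, lie in $[0.09,0.24]$, and have total length at least $0.002$. In every case $\mathcal T$ has the stated length and location.

Fix $t\in\mathcal T$ and the corresponding $s$. Let $s'$ be the largest integer with
\[
D_2:=\rho-(2s'-1)t\ge0.02.
\]
Then $s'\ge1$ and $D_2<0.02+2t\le0.72$. Also $s,s'\le3000\rho$, so $s\beta$ and $s'\beta$ are at most $3\cdot10^{-6}$. We record that
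\begin{equation}\label{gain}
s(1-t)+s't=\rho+\frac{1-D_1-D_2}{2}\ge\rho+0.115.
\end{equation}

Let $M=2^jk^{1-t}$ and $Q=2^{j'}k^{t+\beta}$, where $0\le j,j'<\lfloor\beta\lambda/\log2\rfloor$. Since $\beta\lambda\ge c_1\lambda^{1/3}$ is large, there are at least $(\beta\lambda)^2$ pairs $(M,Q)$. Let $\mathcal P$ and $\mathcal Q$ be the sets of primes not dividing $d$ in $(M,2M]$ and $(Q,2Q]$. These intervals are contained in the two intervals of the proposition. As $d$ has $O(\lambda^2)$ prime factors, the prime number theorem gives
\begin{equation}\label{prime counts}
|\mathcal P|\ge\frac{M}{2\lambda},\qquad|\mathcal Q|\ge\frac{Q}{2\lambda}.
\end{equation}

\subsection{The exponential sums}

For $1\le h\le H:=\lfloor k^{4\beta}\rfloor$, put
\[
S_h=\frac1{|\mathcal P||\mathcal Q|}\sum_{p\in\mathcal P}\sum_{q\in\mathcal Q}e\left(\frac{hn\overline d}{pq}\right),
\]
where the bar denotes an inverse modulo $pq$. Write $hn/d=A/B$ in lowest terms. Then $hn\overline d\equiv A\overline B\pmod{pq}$. Since $\gcd(n,d)=1$, we have $n\le A\le Hn$. Also $B\le d\le n/k$ and $MQ\ge k$. Thus
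\[
A\ge k^{\rho+1-\beta},\qquad B+\frac{A}{MQ}\le2k^{\rho+5\beta}.
\]
The conditions of Lemma~\ref{bilinear} hold, because $s\le M$, $s'\le Q$, and
\[
(2M)^{2s}Q\le k^{\rho+1-D_1+(2s+2)\beta}\le A,\qquad
(2Q)^{2s'}M\le k^{\rho+1-D_2+(4s'+1)\beta}\le A.
\]
Together with \eqref{gain} and \eqref{prime counts}, the lemma yields
\[
|S_h|^{2ss'}\ll ss'\,s!\,s'!\,(2\lambda)^{s+s'}k^{5\beta-0.115}.
\]
The factor in front of the power of $k$ is $\exp(O(\lambda^{1/3}\log\lambda))$. Hence $|S_h|^{2ss'}\le k^{-1/10}$ for large $k$. As $20ss'\le1.8\cdot10^8\rho^2$, we obtain
\begin{equation}\label{Sh}
|S_h|\le k^{-5\beta},\qquad(1\le h\le H).
\end{equation}

\subsection{Counting multiples}

Put $\ell=k/(4MQ)$, so that $k^{-3\beta}\le\ell<1$. By Lemma~\ref{ET} and \eqref{Sh}, the proportion of pairs $(p,q)\in\mathcal P\times\mathcal Q$ for which the fractional part of $-n\overline d/(pq)$ lies in $(0,\ell]$ is
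\[
\ell+O(k^{-4\beta}+\lambda k^{-5\beta})\ge\ell/2.
\]
Here we used $k^\beta\ge\exp(c_1\lambda^{1/3})$. For such a pair, write the fractional part as $i/(pq)$. Then $1\le i\le k$ and $pq\mid n+id$.

By \eqref{prime counts}, each pair $(M,Q)$ thus provides at least $k/(32\lambda^2)$ triples $(i,p,q)$ counted by $\sum_iu_i(t)v_i(t)$. Summing over the pairs $(M,Q)$ completes the proof. \qed

\section{Proof of Theorem~\ref{large}}

If $k^2\le n\le k^{1000}$, the result follows from Theorem~\ref{small}. So let $r>1000$, and put
\[
R=\min\left\{\frac{r}{1000},\ \frac{\lambda}{10^4\log\lambda}\right\},\qquad y=\frac{Rk\lambda}{20}.
\]
For large $k$ we have $R\ge1$, $k<y\le k\lambda^2\le k^2$ and $\pi(y)\le Rk/10$. It is enough to show that $P>y$, so suppose that $P\le y$.

By Lemma~\ref{erdos}, at most $k/500+4\pi(k)$ indices have $a_i>n^{1/2}$. A prime greater than $k$ divides at most one of the numbers \eqref{block}, so at most $\pi(y)/R\le k/10$ of the $b_i$ have more than $R$ distinct prime factors. This leaves at least $k/2$ indices for which $b_i\ge n^{1/2}$ and $b_i$ has at most $R$ distinct prime factors.

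Put $\delta=1/(4R)$ and $l=\lceil\delta r\rceil\ge250$. For each remaining index, $b_i$ is divisible by a prime power $p^j\ge n^{2\delta}$. Since $p\le k^2$, we have $j\ge\delta r$, and hence $j\ge l$. Different indices give different primes. So there are at least $k/2$ primes $p\in(k,y]$ such that $p^l$ divides one of the numbers \eqref{block}.

Now take $H=\lfloor\lambda^7/8\rfloor$. Every integer $X\ge k$ satisfies
\[
n\le X^{l/\delta},\qquad X^{\delta/320}\ge k^{1/(1280R)}\ge\lambda^7\ge8H.
\]
Cover $(k,y]$ by at most $y/H+1$ intervals $[X,X+H]$ with integers $X\ge k$. By Proposition~\ref{powers}, the number of primes just found is at most
\[
2400R\left(\frac yH+1\right)\ll\frac{k}{\lambda^4}.
\]
This is a contradiction for large $k$. \qed

\section{Proof of Proposition~\ref{powers}}

Put $K=\lceil l/\delta\rceil$ and $D=4K$. Then $d\le n\le X^K$ and $l\le K\le2l/\delta$. The hypothesis on $H$ ensures that $X\ge8H$.

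\subsection{The auxiliary functions}

Consider the functions
\[
f(x)=\sum_{a=1}^l\gamma_ax^{-a},\qquad \gamma_a\in\mathbb Z,
\]
and write $f_j=f^{(j)}(X)/j!$. There are more than $X^{Kl}$ such functions with $0\le\gamma_a\le X^K$. To each we attach the point $(nf_j,df_j)_{0\le j<D}$ of $(\mathbb R/\mathbb Z)^{2D}$. Divide this torus into $\lfloor X^{l/8}\rfloor^{2D}\le X^{Kl}$ equal cubes, and subtract two functions whose points lie in the same cube. We obtain $f\ne0$ with $|\gamma_a|\le X^K$, and integers $y_j$ and $z_j$, such that
\[
|nf_j-y_j|\le2X^{-l/8},\qquad|df_j-z_j|\le2X^{-l/8},\qquad(0\le j<D).
\]
Define
\[
E_0(x)=nf(x)-\sum_{j<D}y_j(x-X)^j,\qquad E_1(x)=df(x)-\sum_{j<D}z_j(x-X)^j.
\]
These are Laurent polynomials with integer coefficients and exponents in $[-l,D-1]$. Their polar parts are $nf$ and $df$, so neither is zero.

On the complex disc $|x-X|\le X/2$ we have $|f(x)|\le X^K\sum_{a\ge1}(2/X)^a\le X^K$. Cauchy's inequality gives $|f_j|\le X^K(2/X)^j$. Hence, for $|x-X|\le2H$ and $\nu=0,1$,
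\begin{equation}\label{E small}
\begin{split}
|E_\nu(x)|&\le2X^{-l/8}\sum_{j<D}(2H)^j+X^{2K}\sum_{j\ge D}(4H/X)^j\\
&\le2X^{-l/8}(2H)^D+2X^{-2K}(4H)^D\\
&\le(8H)^DX^{-l/8}\le X^{-l/10}.
\end{split}
\end{equation}
The last step uses $D\le8l/\delta$ and $8H\le X^{\delta/320}$.

\subsection{Counting zeros}

Suppose that $m\in[X,X+H]$ and $m^l\mid n+id$, where $0\le i\le X$. Put $\Phi=E_0+iE_1$. For every $\tau\ge0$, the number $m^\tau\Phi^{(\tau)}(m)/\tau!$ is an integer. This is clear for the polynomial part of $\Phi$, and the polar part contributes
\[
\sum_{a=1}^l\gamma_a\binom{-a}{\tau}\frac{n+id}{m^a}.
\]
On the other hand, \eqref{E small} and Cauchy's inequality on the circle $|x-m|=1$ show that
\[
\left|\frac{m^\tau\Phi^{(\tau)}(m)}{\tau!}\right|\le(2X)^{\tau+1}X^{-l/10}<1,\qquad(\tau+1\le l/20).
\]
Therefore $\Phi$ vanishes at $m$ to order at least $T=\lfloor l/20\rfloor$. Since $l\ge100$, we have $T-1\ge3l/100$.

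The Wronskian
\[
W=E_0E_1'-E_0'E_1=\Phi E_1'-\Phi'E_1
\]
does not depend on $i$. It vanishes to order at least $T-1$ at every $m$ counted by the proposition. If $W\ne0$, it has at most $2(D+l)\le18l/\delta$ nonzero roots, counted with multiplicity. The number of $m$ is then at most $600/\delta$.

If $W=0$, then $E_0$ and $E_1$ are proportional, and comparing polar parts gives $E_1=(d/n)E_0$. Thus $\Phi=(1+id/n)E_0$, and $E_0$ itself vanishes to order at least $T$ at every $m$. As $E_0$ has at most $D+l$ nonzero roots, the same bound holds. \qed

\section{Background results}

\subsection{Primes and sieves}

\begin{lemma}[Siegel--Walfisz; see {\cite[Chapter 5]{IK}}]\label{SW}
For $A>0$, $x\ge3$, $d\le(\log x)^A$ and $\gcd(n,d)=1$,
\[
\sum_{\substack{p\le x\\ p\equiv n\ (\mathrm{mod}\ d)}}\log p=\frac{x}{\varphi(d)}+O_A\left(\frac{x}{(\log x)^A}\right).
\]
\end{lemma}

The next lemma is the upper bound sieve \cite[Theorem 2.2]{HR}, applied with one residue class for each prime $p\le K$ not dividing $d$.

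\begin{lemma}\label{sieve}
Let $K\ge2$ be real and $\gcd(u,d)=1$. Among at most $K+1$ consecutive terms of the progression $u+jd$, the number having no prime factor $\le K$ is
\[
\ll\frac{d}{\varphi(d)}\cdot\frac{K}{\log K}.
\]
\end{lemma}

\begin{lemma}\label{harmonic}
Let $\kappa=\sum_{p\mid d}\log p/(p-1)$. If $Y>0$ and $\log Z\ge\max\{2\kappa,1\}$, then
\[
\frac{d}{\varphi(d)}\sum_{\substack{Y\le a\le YZ^2\\ \gcd(a,d)=1}}\frac1a\le8\log Z.
\]
\end{lemma}

\begin{proof}
Let $w$ run over the positive integers all of whose prime factors divide $d$. Then $\sum1/w=d/\varphi(d)$ and $\sum(\log w)/w=\kappa d/\varphi(d)$. By Markov's inequality, $\sum_{w\le Z}1/w\ge d/(2\varphi(d))$. The products $aw$ with $w\le Z$ are distinct integers in $[Y,YZ^3]$, so their reciprocals sum to at most $1+3\log Z$.
\end{proof}

The following estimate is the device of Erd\H{o}s \cite{Er55}.

\begin{lemma}\label{erdos}
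In the notation of Section~\ref{discussion},
\[
\sum_{i\le k}\log a_i\le k\log k+\pi(k)\log 2n.
\]
\end{lemma}

\begin{proof}
Primes dividing $d$ divide no term. For any other prime $p\le k$, choose an index $i_p$ at which the power of $p$ in $n+id$ is greatest. That power is at most $2n$. For $i\ne i_p$, the power of $p$ in $n+id$ divides $i-i_p$. The product of these powers therefore divides $(i_p-1)!\,(k-i_p)!$, and hence divides $k!$. Multiplying over $p$ gives $\prod_ia_i\le k!\,(2n)^{\pi(k)}$.
\end{proof}

\subsection{Exponential sums}

\begin{lemma}[Erd\H{o}s--Tur\'an; see {\cite[Chapter 1]{Mo}}]\label{ET}
Let $\theta_1,\dots,\theta_J$ be real, let $I\subset[0,1)$ be an interval, and let $H$ be a positive integer. The proportion of the $\theta_j$ whose fractional part lies in $I$ is
\[
|I|+O\Bigg(\frac1H+\sum_{h\le H}\frac1h\bigg|\frac1J\sum_{j\le J}e(h\theta_j)\bigg|\Bigg).
\]
\end{lemma}

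\begin{lemma}[Montgomery--Vaughan \cite{MV}]\label{mean}
Let $T,V>0$. If finitely many real numbers $\mu_j$ differ pairwise by at least $1/V$, then for any complex $\alpha_j$,
\[
\int_0^T\Big|\sum_j\alpha_je(\mu_jv)\Big|^2dv\ll(T+V)\sum_j|\alpha_j|^2.
\]
\end{lemma}

The last lemma is a form of Karatsuba's estimate \cite{Ka}; compare \cite{FI,BG}. Our phase has both a real and a modular part, and either may dominate. We give a proof that treats them together, using the double large sieve of Bombieri and Iwaniec \cite{BI} on $\mathbb R\times\mathbb Z/B\mathbb Z$.

\begin{lemma}\label{bilinear}
Let $A$ and $B$ be coprime positive integers. Let $\mathcal P\subset(M,2M]$ and $\mathcal Q\subset(Q,2Q]$ be nonempty sets of primes not dividing $B$. Let $s\le M$ and $s'\le Q$ be positive integers with
\[
(2M)^{2s}Q\le A,\qquad(2Q)^{2s'}M\le A.
\]
Then the average $S$ of $e(A\overline B/(pq))$ over $\mathcal P\times\mathcal Q$, where $B\overline B\equiv1\pmod{pq}$, satisfies
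\[
|S|^{2ss'}\ll ss'\left(B+\frac{A}{MQ}\right)\frac{s!}{|\mathcal P|^s}\cdot\frac{s'!}{|\mathcal Q|^{s'}}.
\]
\end{lemma}

\begin{proof}
For a rational $\xi$ whose denominator is coprime to $B$, let $[\xi]$ be its residue modulo $B$. Put $x=A/B$ and
\[
\psi(\xi)=e(x\xi)\,e(-A[\xi]/B).
\]
This is an additive character on the ring of such rationals. For $m$ coprime to $B$ we have $\overline B/m+\overline m/B\equiv1/(Bm)\pmod1$, the inverses being taken modulo $m$ and $B$ respectively. Hence $e(A\overline B/(pq))=\psi(1/(pq))$.

Write $\mathbb E$ for an average over independently chosen primes from $\mathcal P$ or $\mathcal Q$, and put
\[
\xi=\frac1{p_1}+\dots+\frac1{p_s},\qquad\zeta=\frac1{q_1}+\dots+\frac1{q_{s'}}.
\]
By H\"older's inequality, there are numbers $\varepsilon_p$ of modulus $1$ such that
\[
|S|^{s'}\le\mathbb E_p\big|\mathbb E_q\psi(1/(pq))\big|^{s'}=\mathbb E_\zeta\mathbb E_p\,\varepsilon_p\psi(\zeta/p).
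\]
A second application gives
\begin{equation}\label{holder}
|S|^{ss'}\le\mathbb E_\zeta\big|\mathbb E_p\,\varepsilon_p\psi(\zeta/p)\big|^s=\sum_\zeta\omega_\zeta\Big|\sum_\xi\alpha_\xi\psi(\xi\zeta)\Big|.
\end{equation}
Here the sums run over distinct values, $\omega_\zeta$ is the probability of the value $\zeta$, and $|\alpha_\xi|$ is at most the probability of the value $\xi$. Every prime in $\mathcal P$ exceeds $s$, so $\xi$ determines $p_1,\dots,p_s$ up to order. The same holds for $\zeta$. Therefore
\begin{equation}\label{norms}
\sum_\xi|\alpha_\xi|^2\le\frac{s!}{|\mathcal P|^s},\qquad\sum_\zeta\omega_\zeta^2\le\frac{s'!}{|\mathcal Q|^{s'}}.
\end{equation}

We have $0<\xi\le U:=s/M$ and $0<\zeta\le V:=s'/Q$. If $\xi\ne\xi'$ and $[\xi]=[\xi']$, then $\xi-\xi'$ is a nonzero multiple of $B$ divided by a positive integer not exceeding $(2M)^{2s}$. Hence
\[
|\xi-\xi'|\ge\frac{BQ}{A}\ge\frac1{xV}.
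\]
In the same way, distinct values of $\zeta$ with the same residue differ by at least $\Delta:=1/(xU)$.

For each residue $g$ modulo $B$, define
\[
F_g(v)=\sum_\xi\alpha_\xi\,e(-Ag[\xi]/B)\,e(x\xi v).
\]
The inner sum in \eqref{holder} is $F_{[\zeta]}(\zeta)$. Any continuously differentiable function $F$ satisfies
\[
|F(\zeta)|^2\le2\int_\zeta^{\zeta+\Delta}\left(\Delta^{-1}|F(v)|^2+\Delta|F'(v)|^2\right)dv.
\]
The spacing of the $\zeta$ thus gives
\[
\sum_\zeta|F_{[\zeta]}(\zeta)|^2\le2\sum_{g\bmod B}\int_0^{V+\Delta}\left(\Delta^{-1}|F_g(v)|^2+\Delta|F_g'(v)|^2\right)dv.
\]
Since $\gcd(A,B)=1$, orthogonality shows that
\[
\sum_{g\bmod B}|F_g(v)|^2=B\sum_{g\bmod B}\Big|\sum_{[\xi]=g}\alpha_\xi e(x\xi v)\Big|^2.
\]
The same identity holds for $F_g'$, with each coefficient multiplied by a factor of modulus $2\pi x\xi\le2\pi/\Delta$. Within one residue class, the frequencies $x\xi$ differ by at least $1/V$. So Lemma~\ref{mean} yields
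\[
\sum_\zeta|F_{[\zeta]}(\zeta)|^2\ll\frac{B(V+\Delta)}{\Delta}\sum_\xi|\alpha_\xi|^2=\left(B+\frac{ss'A}{MQ}\right)\sum_\xi|\alpha_\xi|^2.
\]
The lemma follows on applying Cauchy's inequality to \eqref{holder} and using \eqref{norms}.
\end{proof}

\end{document}
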